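\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\newtheorem{co}[theo]{Corollary}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\V}{\mathcal V}
\newcommand{\HH}{\mathcal H}
\newcommand{\C}{\mathcal C}
\newcommand{\kk}{\mathfrak k}
\newcommand{\lf}{\mathfrak l}
\newcommand{\su}{\mathfrak{su}(2)}
\newcommand{\R}{\mathbb R}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ob}{\overline\omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pf}{\noindent{\it Proof: }}
\newcommand{\QED}{\hfill{\bf Q.E.D.}\vspace{3mm}}

\title{\Large\bf Existence theorems for strong HKT manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct compact simply connected strong HKT manifolds with arbitrary second Betti number in every dimension $4n\ge 8$. When $b_2>0$ they are not homotopy equivalent to products of Lie groups and hyperk\"ahler manifolds. The closedness of the torsion turns out to be a prescribed $Q$-curvature equation on a 4-dimensional anti-self-dual leaf space, and we solve it with positive scalar curvature whenever the evident necessary conditions hold. This gives a classification, in terms of anti-self-dual conformal structures and instantons, of all compact strong HKT manifolds of dimension 8, and of those of any dimension whose Bismut holonomy reduces to $Sp(1)$.
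\\[5mm]
{\bf Running title:} Existence theorems for strong HKT manifolds
\\[2mm]
{\bf MS classification:} 53C55; 53C26; 53C18
\end{abstract}

\section{Introduction and statement of the results}

In \cite{AI} Alexandrov and Ivanov obtained vanishing theorems for compact Hermitian manifolds whose Bismut connection \cite{B} has closed torsion and non-negative Ricci form. The borderline case is that of zero Ricci form. Two kinds of Bismut connections with zero Ricci form occur in their paper: the flat ones on compact Lie groups and those of HKT manifolds. A $4n$-dimensional hyper-Hermitian manifold is called HKT if its three complex structures have the same Bismut connection $\nabla$ \cite{HP,GP}. The holonomy of $\nabla$ then lies in $Sp(n)$. The structure is called {\it strong} if the torsion 3-form $H$ is closed. Strong HKT manifolds are target spaces of $(4,0)$-supersymmetric sigma models, and each of their Hermitian structures is a fixed point of the pluriclosed flow.

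On the other hand, compact examples are scarce. There are the hyperk\"ahler manifolds, the Lie groups of Spindel, Sevrin, Troost and Van Proeyen \cite{SSTV} and Joyce \cite{J}, and quotients of products of these, such as the mapping tori of \cite{BFG}. We know of no compact example in the literature whose universal cover is not diffeomorphic to such a product. Recent work points towards rigidity. Brienza, Fino, Grantcharov and Verbitsky \cite{BFGV} proved rigidity theorems for solvmanifolds and for parallel torsion, and described a foliation with 4-dimensional leaves in dimension 8. A reduction of the 8-dimensional problem to a non-linear equation on an anti-self-dual base appears in the work of Gutowski and Papadopoulos \cite{GuP,P}, where topological restrictions are drawn from it in special cases. For a single complex structure, non-flat solutions of the corresponding equations were found by Apostolov, Lahdili and Lee \cite{ALL}.

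The aim of this paper is to show that compact strong HKT manifolds exist in abundance, and to describe all of them in dimension 8. Our first result is the following.

\begin{theo}\label{th1}
a) Let $S$ be a compact 3-Sasakian 7-manifold and let $M\to S$ be a principal $T^{4k+1}$-bundle, $k\ge0$, whose real Chern class is not zero. Then $M$ carries a strong HKT structure.

b) For all $n\ge2$ and $b\ge0$ there is a compact simply connected strong HKT manifold of dimension $4n$ with second Betti number $b$. For $b>0$ it is not homotopy equivalent to the product of a Lie group and a compact hyperk\"ahler manifold.
\end{theo}

The theorem is a special case of a general construction. Let $(B,g_B)$ be an anti-self-dual (ASD) 4-manifold. Take the fibre product of the frame bundle of $\Lambda^+B$ with a principal bundle carrying an ASD connection with curvature $F$. For suitable structure groups the total space is hypercomplex, as in the twisting construction of Joyce \cite{J}. Let $\A$ be its full connection form. An {\it ASD framing} of a manifold $M$ is a structure which has this form locally. The precise definition is in section~\ref{sec2}. The base is then the leaf space of a foliation, and we do not assume that the leaves are closed. Conformal changes of $g_B$ act on ASD framings. We denote by $s$ and $Q$ the scalar curvature and the $Q$-curvature of $g_B$. If $s>0$, then
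\begin{equation}\label{metric}
g=\la\A,\A\ra+\frac{s}{24}\,g_B
\end{equation}
is an HKT metric on $M$. We notice that it is strong exactly when
\begin{equation}\label{main}
Q=4|F|^2
\end{equation}
(Lemma~\ref{torsion}). This equation is linear in the conformal factor, and the difficulty is to keep $s$ positive. We prove

\begin{theo}\label{th2}
Let $M$ be a compact manifold with an ASD framing. The following conditions are equivalent.

a) Some conformal change of the framing has $s>0$ and makes (\ref{metric}) a strong HKT metric.

b) Some conformal change of the framing has $s>0$, and
\begin{equation}\label{top}
\int_M Q\,d\mu=4\int_M|F|^2\,d\mu .
\end{equation}
When they hold, the strong HKT metric in a) is unique.
\end{theo}

Here $d\mu$ is the volume form of $\la\A,\A\ra+g_B$. Both sides of (\ref{top}) are characteristic numbers. In our examples (\ref{top}) is achieved by rescaling the fibre.

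Conversely, the construction exhausts the strong HKT manifolds whose Bismut holonomy is a non-trivial subgroup of $Sp(1)$, apart from local products.

\begin{theo}\label{th3}
Let $(M,g)$ be a compact strong HKT manifold of dimension $4n$ on which the space of $\nabla$-parallel vector fields has dimension $4n-4$. Then one of the following holds.

a) $M$ is locally the product of a Lie group with bi-invariant metric and a hyperk\"ahler 4-manifold.

b) Up to a constant factor in $g$, the structure is given by Theorem~\ref{th2} for an ASD framing, which is unique up to a constant factor in $g_B$.

\noindent In particular, every compact strong HKT 8-manifold is hyperk\"ahler, or Bismut flat, or locally the product of $\R\times S^3$ and a hyperk\"ahler 4-manifold, or as in b) with an abelian instanton $F$.
\end{theo}

The Bismut flat manifolds are locally Lie groups \cite{WYZ}. Thus Theorems~\ref{th2} and \ref{th3} solve the differential equations of the 8-dimensional problem completely. The remaining data are an ASD conformal structure of positive type and a closed ASD 2-form, subject to one numerical condition. In dimensions above 8 the hypothesis of Theorem~\ref{th3} is not automatic, and we do not classify the manifolds with larger holonomy.

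In section~\ref{sec3} we solve the prescribed $Q$-curvature equation on the leaf space. For smooth 4-manifolds the uniqueness statement there is a theorem of Gursky \cite{Gu}. Our use of the maximum principle for the scalar curvature follows Chang, Gursky and Yang \cite{CGY} and Gursky and Malchiodi \cite{GM}. The test metrics of Lemma~\ref{test} were suggested by the Green's function identity of Hang and Yang \cite{HY}. The proof we give is self-contained and applies to orbifolds and to non-closed leaves. The theorems are proved in section~\ref{sec4}, and section~\ref{sec5} contains further examples.

\section{Preliminaries}\label{sec2}

All manifolds are connected, and $(a,b,c)$ is always a cyclic permutation of $(1,2,3)$. For a form $\alpha$ and a complex structure $I$ we put $I^*\alpha=\alpha(I\cdot,\dots,I\cdot)$. The Laplacian is $\Delta=\mathrm{div}\,\mathrm{grad}$.

Let $(M,g,I_1,I_2,I_3)$ be hyper-Hermitian, with $I_1I_2=I_3$ and $\Omega_a=g(I_a\cdot,\cdot)$. The Bismut connection of $(g,I_a)$ is related to the Levi-Civita connection $\nabla^L$ by
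\begin{equation}\label{bismut}
g(\nabla_XY,Z)=g(\nabla^L_XY,Z)+\tfrac12H(X,Y,Z),\qquad H=I_a^*d\Omega_a .
\end{equation}
Its torsion is $H$, which has no $(3,0)+(0,3)$-part. The structure is HKT iff $H$ does not depend on $a$. By (\ref{bismut}), a vector field $\xi$ is $\nabla$-parallel iff it is Killing and $d\xi^\flat=\iota_\xi H$.

The Lee form $\theta$ is defined by $d\Omega_1^{2n-1}=\theta\wedge\Omega_1^{2n-1}$. It is the contraction of $d\Omega_1$ with $\Omega_1$. The next result rests on \cite{IP} and on the gradient property of the generalized Ricci flow; see \cite{GJS,ABLS,BFGV}.

\begin{lem}\label{soliton}
On a compact Hermitian manifold whose Bismut connection has closed torsion and zero Ricci form there is a smooth function $f$ such that $\theta-df$ is $\nabla$-parallel. If $\theta=df$, then $H=0$.
\end{lem}

Let $\kk$ be a Lie algebra with an invariant inner product and orthogonal complex structures $I_1$, $I_2$, $I_3=I_1I_2$ which anticommute and are integrable as left-invariant structures on the group. The left-invariant flat connection is then their common Bismut connection, with torsion $-\la[x,y],z\ra$. We call $\kk$ {\it admissible} if it is given with an orthogonal splitting into ideals $\kk=\su\oplus\lf$ and a unit vector $e_0\in\lf$ such that the vectors $e_a=I_ae_0$ span $\su$ and $[e_a,e_b]=-2e_c$. The simplest example is the abelian algebra $\lf=\R e_0\oplus\mathbb H^k$.

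Let $\kk$ be admissible and $\dim M=\dim\kk+4$. Consider a $\kk$-valued 1-form
$$\A=\sum_a\eta_ae_a+A,$$
where $A$ is $\lf$-valued, and three 2-forms $\omega_a$. Suppose that at each point the components of $\A$ can be completed to a basis of $T^*M$ by covectors $\varepsilon^0,\dots,\varepsilon^3$ such that
$$\omega_a=\varepsilon^0\wedge\varepsilon^a+\varepsilon^b\wedge\varepsilon^c .$$
The common kernel $\V$ of the $\varepsilon^i$ is the vertical bundle. We identify $\xi\in\kk$ with the vertical field on which $\A$ equals $\xi$. A form is {\it horizontal} if it is annihilated by $\V$, and {\it basic} if its differential is horizontal too. On $TM/\V$ the forms $\omega_a$ determine the metric $g_B=\sum(\varepsilon^i)^2$, its volume form $\vol$, its Hodge operator $*$ and complex structures $I_a$. We have
\begin{equation}\label{star}
I_a^*(\beta\wedge\omega_a)=-*\beta
\end{equation}
for horizontal 1-forms $\beta$. The ASD 2-forms are the horizontal 2-forms fixed by all $I_a^*$.

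Suppose further that
\begin{equation}\label{LC}
d\omega_a=2\eta_b\wedge\omega_c-2\eta_c\wedge\omega_b .
\end{equation}
Then vertical fields act on the triple $(\omega_a)$ by infinitesimal rotations. Hence $\V$ is integrable and $g_B$ descends to every local leaf space $U$. The triple defines a map to the frame bundle of $\Lambda^+U$. The tautological forms and the Levi-Civita connection forms of this bundle satisfy (\ref{LC}), and (\ref{LC}) determines the $\eta_a$ algebraically. So the $\eta_a$ are the Levi-Civita connection forms, and
$$d\eta_a=2\eta_b\wedge\eta_c+\tfrac12\mathcal R(\omega_a).$$
Here $\mathcal R$ is the curvature operator of $g_B$, equal to the identity on the unit sphere. Its $\Lambda^+\to\Lambda^+$ block is $W^++s/12$. Its $\Lambda^+\to\Lambda^-$ block has squared norm $|E|^2/4$, where $E$ is the trace-free Ricci tensor (cf. \cite{Bes}).

We call $(\A,\omega_a)$ an {\it ASD framing} if (\ref{LC}) holds, $W^+=0$, and $F=dA+\frac12[A\wedge A]$ is horizontal and ASD. Put $h=s/24$. Then $\F=d\A+\frac12[\A\wedge\A]$ is horizontal and
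\begin{equation}\label{curv}
\F=h\sum_a\omega_ae_a+\F^-,\qquad |\F^-|^2=\tfrac18|E|^2+|F|^2 ,
\end{equation}
where $\F^-$ is ASD. By the Bianchi identity $|F|^2$ is a basic function.

For a basic function $w$, the {\it conformal change} of the framing is
$$\omega_a\mapsto e^{2w}\omega_a,\qquad\eta_a\mapsto\eta_a+\tfrac12I_a^*dw,\qquad A\mapsto A .$$
It preserves (\ref{LC}) and the other two conditions. We mark the quantities of $e^{2w}g_B$ by the index $w$. Recall that
\begin{equation}\label{Q}
6Q=-\Delta s+\tfrac14s^2-3|E|^2
\end{equation}
and that (cf. \cite{CGY,GM})
\begin{equation}\label{change}
e^{4w}Q_w=Q+Pw,\qquad e^{2w}s_w=\sigma_w:=s-6\Delta w-6|dw|^2 ,
\end{equation}
where $P=\Delta^2-\mathrm{div}\,(\frac23s\,g_B-2Ric)\,d$ is the Paneitz operator. Also $e^{4w}|F|_w^2=|F|^2$.

Now let $M$ be compact. Let $v$ be the pull-back by $\A$ of the volume form of $\kk$, and put $d\mu=v\wedge\vol$. Then $d\mu_w=e^{4w}d\mu$. Since $\F$ is horizontal, $dv$ has horizontal degree 2. Therefore
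\begin{equation}\label{stokes}
\int_Mv\wedge d\beta=0\qquad\mbox{for every basic 3-form }\beta .
\end{equation}
So we may integrate by parts as on a compact 4-manifold.

The fields $\xi\in\kk$ are Killing for $g_0=\la\A,\A\ra+g_B$. Let $G$ be the closure in the isometry group of the group generated by their flows. It is compact, and the basic functions are the $G$-invariant ones. On basic functions and 1-forms the Laplacian and the divergence of $g_B$ agree with those of $g_0$. Hence the formula for $P$, read on $(M,g_0)$ with the tensor $\frac23s\,g_B-2Ric$ extended by zero on $\V$, defines a $G$-invariant self-adjoint elliptic operator on $M$. It extends $P$, and we denote it by the same letter.

\section{Prescribing the $Q$-curvature}\label{sec3}

In this section $M$ is compact and has an ASD framing with $s>0$. Integrals are taken over $M$ with respect to $d\mu$. Let $\C$ be the set of smooth basic functions $w$ with $\sigma_w\ge0$. It is convex and is preserved by adding constants. For every smooth basic $w$ we have
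\begin{equation}\label{bound}
\int\sigma_w+6\int|dw|^2=\int s .
\end{equation}

\begin{lem}\label{test}
For every smooth basic function $\varphi$,
$$\sup_{w\in\C}\int\varphi\,(Q+Pw)\ \ge\ (\max\varphi)\int Q .$$
\end{lem}

\pf We may assume that $\varphi$ is not constant. Put $\psi=\max\varphi-\varphi$. Since $\int Pw=0$, we must show that $\inf_\C\int\psi(Q+Pw)\le0$. Apply (\ref{Q}) to $e^{2w}g_B$, drop the term $-3|E_w|^2$ and integrate by parts. As $\Delta_w\psi=e^{-2w}(\Delta\psi+2\la dw,d\psi\ra)$, we obtain
$$6\int\psi\,(Q+Pw)\le\int\sigma_w\Big(\tfrac14\psi\sigma_w-\Delta\psi-2\la dw,d\psi\ra\Big).$$
Let $O$ be the $G$-orbit of a zero of $\psi$. It is a closed submanifold of some codimension $m\ge1$. Let $\varrho$ be a smooth invariant function which equals $\mathrm{dist}(\cdot,O)^2$ near $O$ and is positive off $O$. Every point of $O$ is a minimum of $\psi$. Hence
$$\psi\le C\varrho,\qquad|d\psi|\le C\sqrt\varrho,\qquad-\Delta\psi\le C\sqrt\varrho .$$
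By (\ref{bound}) and the Cauchy--Schwarz inequality, for $w\in\C$ we get
$$\int\psi\,(Q+Pw)\le C'\int\varrho\,\sigma_w^2+C'\Big(\int\varrho\,\sigma_w^2\Big)^{1/2},$$
with $C'$ independent of $w$. It remains to find $w\in\C$ with $\int\varrho\,\sigma_w^2$ arbitrarily small.

Suppose that $\tau\ge0$ is smooth and basic, and that
\begin{equation}\label{ray}
\int\tau\phi^2\ge\int\big(6|d\phi|^2+s\phi^2\big)
\end{equation}
for some function $\phi\not\equiv0$. The first eigenvalue of $-6\Delta+s-t\tau$ on $(M,g_0)$ is positive for $t=0$ and non-positive for $t=1$. So it vanishes for some $t\in(0,1]$. The first eigenfunction $u>0$ is unique up to a factor, hence basic. Then $w=\log u$ has $\sigma_w=t\tau$. Thus it suffices to satisfy (\ref{ray}) with $\int\varrho\tau^2$ small.

If $m\le2$, then $\int\varrho^{-1}=\infty$. For $\delta>0$ take $\phi=1$ and $\tau=c_\delta/(\varrho+\delta)$, where $c_\delta$ is fixed by $\int\tau=\int s$. Then $c_\delta\to0$ as $\delta\to0$, and $\int\varrho\tau^2\le c_\delta\int s$.

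If $m\ge3$, let $\chi:\R\to[0,1]$ be smooth, equal to 1 on $(-\infty,1]$ and to 0 on $[2,\infty)$. Take $\phi=\chi(\varrho/\delta^2)$ and $\tau=N\delta^{-2}\phi$. The right side of (\ref{ray}) is at most $C\delta^{m-2}$, and the left side is at least $cN\delta^{m-2}$ with $c>0$. So (\ref{ray}) holds for a fixed large $N$ and all small $\delta$. Finally $\int\varrho\tau^2\le CN^2\delta^{m-2}\to0$. \QED

\begin{pro}\label{solve}
Let $\nu\ge0$ be a smooth basic function with $\int\nu=\int Q$. Then the equation $Q+Pw=\nu$ has a smooth basic solution $w$. It is unique up to a constant, and $s_w>0$.
\end{pro}

\pf Let $\mathcal K$ be the closure in $L^2(M)$ of $\{w\in\C:\int w=0\}$. By (\ref{bound}) it is convex, bounded in $H^1$ and compact in $L^2$. So $P(\mathcal K)$ is a compact convex set of $G$-invariant distributions. Suppose that it does not contain $\nu-Q$. By the Hahn--Banach theorem there is $\varphi\in C^\infty(M)$ with
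$$\int\varphi\,(\nu-Q)>\sup_{w\in\C}\int\varphi\,Pw .$$
Averaging over $G$, we may take $\varphi$ basic. Then Lemma~\ref{test} gives $\int\varphi\nu>(\max\varphi)\int\nu$, which is impossible since $\nu\ge0$.

Hence $Q+Pw=\nu$ for some $w\in\mathcal K$. This function is $G$-invariant, and it is smooth by elliptic regularity. The inequality $\sigma_w\ge0$ passes to weak limits in $H^1$, so $w\in\C$.

We claim that every solution in $\C$ has $s_w>0$. By (\ref{Q}),
$$-\Delta_ws_w+\tfrac14s_w^2=6Q_w+3|E_w|^2\ge0 .$$
By the strong maximum principle, $s_w>0$ or $s_w\equiv0$. In the second case $u=e^w$ satisfies $6\Delta u=su>0$, which contradicts (\ref{stokes}). This proves the claim.

Let $w+z$ be another basic solution. Then $w+tz$ is a solution for every $t\in\R$. The set of $t$ with $\sigma_{w+tz}>0$ contains 0 and is open. By the claim it is closed, so it is all of $\R$. Now (\ref{bound}) bounds $\int|dw+t\,dz|^2$ independently of $t$. Therefore $dz=0$. \QED

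\section{Existence and classification}\label{sec4}

Given an ASD framing, we extend $I_a$ from $TM/\V$ to $TM$ by requiring $\A\circ I_a=I_a\A$. We write
$$CS(\A)=\la\A\wedge\F\ra-\tfrac16\la\A\wedge[\A\wedge\A]\ra$$
for the Chern--Simons form, so that $d\,CS(\A)=\la\F\wedge\F\ra$.

\begin{lem}\label{torsion}
Let $M$ have an ASD framing with $s>0$. Then the $I_a$ are integrable and the metric (\ref{metric}) is HKT. The fields $\xi\in\kk$ are $\nabla$-parallel, and
$$H=CS(\A)-*dh,\qquad dH=\Big(\tfrac14Q-|F|^2\Big)\vol .$$
\end{lem}

\pf By cyclic symmetry it is enough to consider $I_1$. We show that the differentials of its $(1,0)$-forms have no $(0,2)$-part.

Let $\alpha$ be a $(1,0)$-form on $\kk$. Then $d\,\alpha(\A)=\alpha(\F)-\frac12\alpha([\A\wedge\A])$. The last term has no $(0,2)$-part, because $I_1$ is integrable on $\kk$. Since $\alpha(e_3)=i\alpha(e_2)$, (\ref{curv}) shows that $\alpha(\F)$ is the sum of a $(1,1)$-form and $h\,\alpha(e_2)\varpi$, where $\varpi=\omega_2+i\omega_3$ has type $(2,0)$.

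Locally $\varpi=\zeta^1\wedge\zeta^2$, where $\zeta^1,\zeta^2$ span the horizontal $(1,0)$-forms. By (\ref{LC}),
$$d\varpi=2i\eta_1\wedge\varpi-2i(\eta_2+i\eta_3)\wedge\omega_1 .$$
This has no $(1,2)$-part, so $d\zeta^1$ and $d\zeta^2$ have no $(0,2)$-part. Hence $I_1$ is integrable.

The K\"ahler form is $\Omega_1=\frac12\la I_1\A\wedge\A\ra+h\omega_1$. Therefore
$$d\Omega_1=\kappa+\la I_1\F\wedge\A\ra+dh\wedge\omega_1+2h(\eta_2\wedge\omega_3-\eta_3\wedge\omega_2).$$
Here $\kappa$ is cubic in $\A$ and is given by the same expression as on the group. So $I_1^*\kappa=-\frac16\la\A\wedge[\A\wedge\A]\ra$. Put $\eta_0=\la e_0,\A\ra$. By (\ref{curv}),
$$\la I_1\F\wedge\A\ra=\la I_1\F^-\wedge\A\ra+h(-\eta_0\wedge\omega_1+\eta_3\wedge\omega_2-\eta_2\wedge\omega_3),$$
and thus
$$d\Omega_1=\kappa+\la I_1\F^-\wedge\A\ra+h(-\eta_0\wedge\omega_1+\eta_2\wedge\omega_3-\eta_3\wedge\omega_2)+dh\wedge\omega_1 .$$
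The operator $I_1^*$ sends $\eta_0,\eta_2,\eta_3$ to $-\eta_1,-\eta_3,\eta_2$. It fixes $\omega_1$ and $\F^-$, and changes the signs of $\omega_2$ and $\omega_3$. Using (\ref{star}) we get
$$I_1^*d\Omega_1=I_1^*\kappa+\la\A\wedge\F^-\ra+h\sum_a\eta_a\wedge\omega_a-*dh=CS(\A)-*dh .$$
The result does not depend on the index, so the metric is HKT. Each $\xi\in\kk$ is Killing and $\iota_\xi H=d\la\xi,\A\ra$, so $\xi$ is parallel. Finally, (\ref{curv}) gives
$$dH=\la\F\wedge\F\ra-d*dh=\Big(6h^2-\tfrac18|E|^2-|F|^2-\Delta h\Big)\vol .$$
Since $h=s/24$, this is the stated formula by (\ref{Q}). \QED

\subsection{Proof of Theorem~\ref{th2}}

By (\ref{change}) both sides of (\ref{top}) are conformally invariant. So a) implies b) by Lemma~\ref{torsion}.

Assume b), and start from a framing with $s>0$. The conformal change by $w$ satisfies (\ref{main}) iff $Q+Pw=4|F|^2$. By Proposition~\ref{solve} this equation has a solution, and $s_w>0$. Lemma~\ref{torsion} now gives a). The solution is unique up to a constant, and adding a constant to $w$ changes neither $\A$ nor $s\,g_B$. \QED

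\subsection{Proof of Theorem~\ref{th3}}

Let $\kk$ be the space of parallel vector fields. It is preserved by the $I_a$. Each $\xi\in\kk$ is Killing, and $\mathcal L_\xi H=d\iota_\xi H=dd\xi^\flat=0$ because $dH=0$. So the flow of $\xi$ preserves $\nabla$, and $\mathcal L_\xi$ maps parallel tensors to parallel tensors. In particular $\kk$ is a Lie algebra, with
\begin{equation}\label{bracket}
[\xi,\xi']^\flat=-H(\xi,\xi',\cdot).
\end{equation}
Its inner product is invariant, and the $I_a$ are integrable on it.

Let $\V$ be the subbundle spanned by $\kk$ and let $\HH=\V^\perp$. Then $\HH$ is parallel, has rank 4 and is preserved by the $I_a$. Let $\A:TM\to\kk$ be the orthogonal projection and let $\ob_a$ be the restriction of $\Omega_a$ to $\HH$. In this proof $*$ refers to $g|_\HH$. By (\ref{bracket}), $H$ has no component in $\Lambda^2\V^*\otimes\HH^*$. Since $d\la\xi,\A\ra=\iota_\xi H$, the form $\F=d\A+\frac12[\A\wedge\A]$ is horizontal and
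\begin{equation}\label{Hgen}
H=CS(\A)-*\beta
\end{equation}
for a horizontal 1-form $\beta$.

\vspace{2mm}
{\it Step 1: the self-dual part of $\F$.} Write $\la\xi,\F^+\ra=\sum_a\gamma_a(\xi)\ob_a$. Let $T$ be the torsion of $\nabla$. For horizontal $X,Y$ we have $[\xi,X]=\nabla_\xi X-T(\xi,X)$ and $g(T(\xi,X),Y)=\la\xi,\F(X,Y)\ra$. As $\ob_a$ is parallel, it follows that
\begin{equation}\label{rot}
\mathcal L_\xi\ob_a=2\gamma_b(\xi)\,\ob_c-2\gamma_c(\xi)\,\ob_b .
\end{equation}
The left side is parallel. Hence the $\gamma_a(\xi)$ are constants, that is, $\gamma_a\in\kk^*$.

The component of $H$ in $\V^*\otimes\Lambda^+\HH^*$ is $\sum_a\gamma_a\wedge\ob_a$. It has no $(3,0)$-part for $I_1$, and
$$\gamma_2\wedge\ob_2+\gamma_3\wedge\ob_3=\mathrm{Re}\,\big((\gamma_2-i\gamma_3)\wedge(\ob_2+i\ob_3)\big).$$
So $\gamma_2-i\gamma_3$ has type $(0,1)$, which means $\gamma_2=I_1^*\gamma_3$. Thus $I_2^*\gamma_2=I_3^*\gamma_3$. By cyclic symmetry $\gamma_0:=I_a^*\gamma_a$ does not depend on $a$. If $e_0\in\kk$ is dual to $\gamma_0$, then $e_a=I_ae_0$ is dual to $\gamma_a$.

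\vspace{2mm}
{\it Step 2: the form $\beta$.} Let $f$ be the function of Lemma~\ref{soliton}. We have $d\Omega_a=-I_a^*H$. For $\xi\in\kk$ the function $\theta(\xi)$ therefore involves only the structure constants of $\kk$ and $\gamma_1(I_1\xi)$, and so is constant. Then $\xi f$ is constant, and it vanishes at a maximum of $f$. Hence $f$ is basic.

By (\ref{star}) and (\ref{Hgen}), the purely horizontal part of $d\Omega_a$ is $\beta\wedge\ob_a$. Contracting with $\Omega_1$, we find that the horizontal part of $\theta$ is $\beta$. The form $\theta-df$ is parallel, so it vanishes on $\HH$. Hence $\beta=df$. The forms $d\Omega_a$ and $d\ob_a$ have the same purely horizontal part, so (\ref{rot}) gives
\begin{equation}\label{dob}
d\ob_a=2\gamma_b\wedge\ob_c-2\gamma_c\wedge\ob_b+df\wedge\ob_a .
\end{equation}

\vspace{2mm}
{\it Step 3: the case $e_0=0$.} Now $\F$ is ASD, and $dH=0$ reads $\Delta f=-|\F|^2$ for the transverse metric $g|_\HH$. Formula (\ref{stokes}) holds here as well, since its proof used only that $\F$ is horizontal. It gives $\F=0$, and then $f$ is constant. So $H$ is a section of $\Lambda^3\V^*$. By (\ref{bismut}), $\V$, $\HH$ and the $\ob_a$ are parallel for the Levi-Civita connection. This is case a).

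\vspace{2mm}
{\it Step 4: the case $e_0\ne0$.} Multiplying $g$ by a constant multiplies $H$ and $\ob_a$ by the same constant, and does not change the 1-forms $\gamma_a$. So we may assume $|e_0|=1$. Then $e_0,\dots,e_3$ are orthonormal.

Formula (\ref{rot}) defines a representation of $\kk$ on the span of the $\ob_a$. Its kernel is the ideal $\lf=\{e_1,e_2,e_3\}^\perp$, which contains $e_0$. The orthogonal complement of $\lf$ is also an ideal, and it acts faithfully. Computing commutators from (\ref{rot}) gives $[e_a,e_b]=-2e_c$. Thus $\kk$ is admissible, and $\eta_a=\gamma_a$.

Put $\omega_a=e^{-f}\ob_a$. Then (\ref{dob}) becomes (\ref{LC}). By Step 1,
$$\F^+=e^f\sum_a\omega_ae_a .$$
The $\lf$-component of this identity says that $F$ is ASD. The $\su$-component says that $\frac12(W^++s/12)=e^f$ as endomorphisms of $\Lambda^+$, that is, $W^+=0$ and $s=24e^f>0$. So $(\A,\omega_a)$ is an ASD framing and $g$ is the metric (\ref{metric}). This is case b).

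Consider any ASD framing which gives the same HKT structure. By Lemma~\ref{torsion} its vertical fields are parallel, so they form $\kk$. This determines $\A$, and (\ref{curv}) determines the splitting of $\kk$ and the forms $h\omega_a$. By (\ref{LC}) the function $h$ is then determined up to a constant factor.

Finally, let $n=2$ and suppose that $M$ is neither hyperk\"ahler nor Bismut flat. By Lemma~\ref{soliton}, $\kk\ne0$. Its dimension is divisible by 4 and is less than 8, so it equals 4. In case a) the group is non-abelian because $H\ne0$, and so it is locally $\R\times S^3$. In case b) we have $\lf=\R e_0$. \QED

\subsection{Proof of Theorem~\ref{th1}}

The cone over $S$ is hyperk\"ahler, with K\"ahler forms $\frac12d(r^2\eta_a)$. Restricting these to $r=1$ we get
$$d\eta_a=2\eta_b\wedge\eta_c+2\omega_a ,$$
where the $\omega_a$ are the transverse K\"ahler forms. Differentiation gives (\ref{LC}). Hence $\mathcal R(\omega_a)=4\omega_a$. This means that $W^+=0$, $E=0$ and $s=48$, so that $Q=96$.

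We use two results of Galicki and Salamon \cite{GS}: $b_3(S)=0$, and every harmonic 2-form on $S$ is horizontal and of type $(1,1)$ for all three transverse complex structures. Such a form is therefore ASD.

a) Choose a connection $(\alpha_0,\dots,\alpha_{4k})$ on $M\to S$ whose curvature forms $d\alpha_j$ are harmonic. They are not all zero. For $\lambda>0$ put $A=\lambda(\alpha_0,\dots,\alpha_{4k})$, with values in the abelian algebra $\lf=\R e_0\oplus\mathbb H^k$. This defines an ASD framing of $M$ with $s>0$. Condition (\ref{top}) becomes
$$96\,\mathrm{Vol}(S)=4\lambda^2\sum_j\int_S|d\alpha_j|^2 ,$$
which holds for one value of $\lambda$. Theorem~\ref{th2} now gives a strong HKT structure.

b) Put $k=n-2$. By the theorem of Boyer, Galicki, Mann and Rees \cite{BGMR} there is a compact simply connected 3-Sasakian 7-manifold $S$ with $b_2(S)=b+4k+1$. Choose the $4k+1$ Chern classes of $M\to S$ to be part of a basis of $H^2(S,\mathbb Z)$. By the homotopy sequence $M$ is simply connected. By the Leray--Serre spectral sequence $H^2(M,\R)$ is the quotient of $H^2(S,\R)$ by the span of the Chern classes. So $b_2(M)=b$.

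Since $b_4(S)=b_3(S)=0$, all products of classes in $H^2(M,\R)$ vanish. Suppose that $M$ is homotopy equivalent to $K\times Y$, with $K$ a Lie group and $Y$ compact hyperk\"ahler. A K\"ahler class of $Y$ has non-zero square unless $Y$ is a point. So $M$ is homotopy equivalent to the simply connected group $K$, and $b=0$. \QED

\section{Examples}\label{sec5}

\subsection{Smooth anti-self-dual bases}

Let $B$ be a compact simply connected ASD 4-manifold with positive scalar curvature. Denote by $S(B)$ the $SO(3)$-bundle of frames of $\Lambda^+B$.

\begin{co}
Let $L\to B$ be a circle bundle. Suppose that $b_2(B)\le3$ and $L$ is non-trivial, or that $b_2(B)=4$ and $L$ is trivial. Then the 8-manifold $S(B)\times_BL$ carries a strong HKT structure.
\end{co}

\pf The Weitzenb\"ock formula gives $b^+(B)=0$. Hence $L$ has a connection $\alpha$ with ASD curvature, and $2\chi+3\tau=4-b_2(B)$. For $\lambda>0$ the form $A=\lambda\alpha\,e_0$ defines an ASD framing. The Gauss--Bonnet and signature formulae give $\int_BQ=4\pi^2(2\chi+3\tau)$, and $\int_B|d\alpha|^2=-4\pi^2c_1(L)^2$. So (\ref{top}) reads
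$$4-b_2(B)=-4\lambda^2c_1(L)^2 .$$
The intersection form is negative definite, so this has a solution $\lambda>0$ exactly in the stated cases. \QED

LeBrun \cite{L} constructed such metrics on the connected sums $k\overline{{\bf CP}^2}$ for all $k$, so every case of the corollary occurs. For $k=1$ and a generator $c_1(L)$ we get $\lambda^2=3/4$, the Fubini--Study metric itself solves (\ref{main}), and we recover $SU(3)$. For $k=4$ the solution has $Q=0$, and the manifold is $S^1\times S(B)$.

\subsection{Non-abelian instantons}

For every compact Lie group $K$ there is a torus $T$ such that $K\times T$ has a left-invariant hypercomplex structure compatible with a bi-invariant metric \cite{SSTV,J,GP}.

\begin{co}
Let $S$ be a compact 3-Sasakian 7-manifold. Let $N\to S$ be a principal $K$-bundle with a connection whose curvature is horizontal, ASD and not identically zero. Then $S^1\times T\times N$ carries a strong HKT structure.
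\end{co}

\pf Take $\lf=\R e_0\oplus\mathrm{Lie}(K\times T)$, with $e_0$ central, and use the trivial connection on $S^1\times T$. This gives an ASD framing with $s=48$ and $F\not\equiv0$. Multiplying the inner product of $\lf$ by a constant, and renormalizing $e_0$, keeps $\kk$ admissible and multiplies $|F|^2$ by that constant. So (\ref{top}) can be satisfied, and Theorem~\ref{th2} applies. \QED

In particular, every non-flat instanton on $S^4$, of any charge and with any compact structure group, gives a compact strong HKT manifold after it is pulled back to $S^7$. For $K=SU(2)$ these manifolds are 12-dimensional: each is the product of $T^2$ and an $S^3$-bundle over $S^7$.

\end{document}
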